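# Calabi–Yau 3-folds without small extremal rays: the sharp bound for the Picard number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nikulin and Shokurov proved that a 3-dimensional Calabi–Yau manifold with Picard number $\rho>40$ has a small extremal ray or a non-zero real nef class of cube zero. We prove that already for $\rho>5$ it has a small extremal ray or a fibration onto a curve or a surface. Nothing is assumed about the nef cone. The constant $5$ is optimal, even for the weaker conclusion of Nikulin and Shokurov.

## 0. Introduction

All varieties are complex and projective. A *Calabi–Yau manifold* is a smooth 3-fold $X$ with $K_X\sim0$ and $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$. A *fibration* of $X$ is a morphism with connected fibres onto a normal curve or surface.

Using the diagram method, Nikulin and Shokurov [N, Theorem 0.1] showed that if $\rho(X)>40$, then $X$ has a small extremal ray or a nef class $h\ne0$ with $h^3=0$. Their class $h$ is real. They obtain a rational one when the nef cone is finite polyhedral [N, Theorem 0.1′]. The constant $40$ is still the one quoted in the recent work [Xu], and we know of no earlier improvement. We prove:

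**Theorem 0.1.** *Let $X$ be a Calabi–Yau manifold with $\rho(X)>5$. Then at least one of the following holds.*

*(i) $X$ has a small extremal ray.*

*(ii) $X$ has a fibration. In particular, it has a rational nef class $h\neq0$ with $h^3=0$.*

**Theorem 0.2.** *There is a Calabi–Yau manifold with $\rho(X)=5$ and without small extremal rays, on which every real nef class $h\ne0$ has $h^3>0$.*

The proofs are completed in Sects. 4.1 and 4.2. Theorem 0.1 is an analogue of the fact that a K3 surface of Picard number at least $5$ is elliptic [PS].

Sects. 1 and 2 describe the divisorial extremal rays. We take from [N] the use of the two-dimensional cones of curves of their divisors, the configurations $\mathfrak B_2$ and $\mathfrak C_2$, chains, Lannér diagrams, and Shokurov's bound on lengths. In place of counting faces we use a Lefschetz theorem, in the spirit of Casagrande's work on Fano manifolds [Ca]. In the main case, the nef cone turns out to be a cone over a product of simplices (Basic Theorem 2.3.1).

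Sect. 3 treats non-polyhedral nef cones. The use of rational points of the intersection cubic goes back to Wilson [W1]; see also [DF]. We combine it with Margulis' theorem on values of quadratic forms. The map $x\mapsto x^2$ used there was studied in [LX] and is applied to Calabi–Yau 3-folds in [Xu].

## 1. Divisorial extremal rays

### 1.1. Known results

We write $NEF(X)\subset N^1(X)$ and $\overline{NE}(X)\subset N_1(X)$ for the nef and Mori cones, and put $\rho=\rho(X)$, $c_2=c_2(X)$. Equalities of classes are numerical. The letter $A$ denotes an ample class, and $H$ a rational big and nef class.

**(K1) Cone and contraction theorems** ([KM, Ch. 3], [W2]). An effective $\mathbb R$-divisor which is not nef is negative on an extremal ray having a birational contraction. The face of $\overline{NE}(X)$ orthogonal to a big and nef class is spanned by finitely many such rays. A multiple of $H$ defines a birational contraction $f_H$.

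We denote by $\operatorname{Exc}(H)$ the exceptional locus of $f_H$, and by $Z(H)$ the set of prime divisors which $f_H$ maps to points.

**(K2) Hodge index theorem.** Let $w$ be a nef class or a prime divisor. If $wx^2>0$ and $wxz=0$, then $wz^2\le0$, with equality only if $wz=0$ in $N_1(X)$. Moreover, $Az=0$ implies $z=0$.

**(K3) Lefschetz theorem.** If $zH^2=z^2H=0$, then $z$ is a linear combination of members of $Z(H)$.

Indeed, by (K2) the hypothesis is the rational linear condition $zH=0$, so we may take $z$ integral. On a general $S\in|mH|$ it is numerically trivial, hence torsion, since $h^1(\mathcal O_S)=0$. By [RS, Theorem 2], the kernel of $\operatorname{Pic}X\to\operatorname{Pic}S$ is generated by $Z(H)$.

**(K4) Semiampleness.** A nef Cartier divisor $L$ is semiample if it has an effective multiple or if $c_2L>0$ ([O]; see [LOP, Proposition 2.2]).

The first assertion is log abundance. The second is stated there for simply connected $X$. In general, $X$ has a finite étale cover which is simply connected, abelian, or the product of a K3 surface and an elliptic curve. In the last two cases every rational nef class is numerically effective as a $\mathbb Q$-divisor. In all cases we push an effective representative down to $X$.

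**(K5) The second Chern class.** It is non-negative on $NEF(X)$ [Mi], and it is non-zero if $\rho\ge4$ [OS, Theorem 0.1]. If $f:X\to Y$ contracts a divisor onto a curve $C$, then $c_2f^*L\ge\frac32LC$ for every nef $L$ on $Y$. This follows from the non-negativity of the orbifold second Chern class of $Y$ [SW]; see also [Xu, Lemma 2.1].

### 1.2. General results

*Until the end of Sect. 4.1, $X$ has no small extremal ray and no fibration.* By (K4):

$$\text{a rational nef class }L\neq0\text{ is big if it is effective or if }c_2L>0.\tag{1-1}$$

Let $r_i$, $i\in I$, generate the extremal rays having birational contractions. The curves of $r_i$ sweep out a prime divisor $D_i$, and we say that $D_i$ *carries* $r_i$. We have $r_iD_i<0$, and $r_iD\ge0$ for every other prime divisor $D$. As in [N], the ray has *type (I)* if $D_i$ is contracted to a point, and *type (II)* if it is contracted to a curve. Let $N(D)\subset N_1(X)$ be the span of the curves on $D$.

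**Lemma 1.2.1.** *(1) The dimension of $N(D_i)$ is $1$ for type (I) and $2$ for type (II). If $xr_i=0$, then $xD_i\in\mathbb Rr_i$ and $x^2D_i=0$.*

*(2) Let a prime divisor $D\neq D_i$ meet $D_i$. If $r_iD=0$, then $r_i$ has type (II) and all curves of $D\cap D_i$ lie in its ray. If $r_iD>0$, then $N(D_i)=\langle r_i,DD_i\rangle$.*

*(3) We can take for $r_i$ the class of an integral cycle with $r_iD_i=-2$ for type (II), and $r_iD_i\in\{-1,-2,-3\}$ for type (I).*

*Proof.* Let $f$ be the contraction. The kernel of $f_*$ on $N_1(X)$ is $\mathbb Rr_i$, and $r_i^\perp$ consists of pull-backs. This gives (1).

In (2), $D\cap D_i$ is a non-empty curve. For type (I) this forces $r_iD>0$. For type (II) it dominates $f(D_i)$ exactly when $r_iD>0$.

Part (3) is due to Wilson and Shokurov. Let $\pi:\tilde D\to D_i$ be the minimal resolution of the normalization. Then $\pi^*D_i=K_{\tilde D}+\Delta$ with $\Delta\ge0$. For type (II), a component $C$ of a general fibre has $-2\le K_{\tilde D}C\le \pi^*D_i\cdot C<0$, and we take $C$ or $2C$. For type (I), $-K_{\tilde D}$ is big, so $\tilde D$ is a plane or is ruled. We take a general line or fibre. ∎

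We fix this normalization. By (1), a divisor $E$ carries at most two rays. If it carries two, say $e$ and $e'$, it has *type $\mathfrak B_2$*. Then $N(E)=\langle e,e'\rangle$, and (1) gives

$$Exx'=\mu\big((ex)(e'x')+(e'x)(ex')\big),\qquad\mu>0.\tag{1-2}$$

A suitable positive combination $A$ of supporting classes of $e$ and $e'$ has $Ae=Ae'$. By (K1), the class $H_E=A+\frac12(Ae)E$ is big and nef. It has $\operatorname{Exc}(H_E)=E$ and $Z(H_E)=\{E\}$.

**Lemma 1.2.2.** *The locus $\operatorname{Exc}(H)$ is the union of the $D_i$ with $Hr_i=0$. Let $\mathcal E$ be one of its connected components, and consider the $H$-trivial rays carried by divisors of $\mathcal E$. Some effective divisor $B_{\mathcal E}$ supported on $\mathcal E$ is negative on all of these rays. Every $H$-trivial curve in $\mathcal E$ is a non-negative combination of them.*

*Proof.* Write $H=A+B$ with $B$ effective. Then $B$ is negative on the $H$-trivial rays. It remains so after we remove the components carrying none of them. Hence all $H$-trivial curves lie on the remaining components. Let $B_{\mathcal E}$ be the part supported on $\mathcal E$. A curve in $\mathcal E$ is orthogonal to $B_{\mathcal E'}$ for $\mathcal E'\ne\mathcal E$, which gives the last assertion. ∎

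Call a finite set of prime divisors *elliptic* if it supports no non-zero effective nef divisor. The components of $\operatorname{Exc}(H)$ form an elliptic set, by the negativity lemma. A non-elliptic set supports a rational big and nef divisor, by (K1) and (1-1).

**Lemma 1.2.3.** *(1) Given $H$ and an elliptic set $\mathcal D$, there is a nef class $H'=H+\sum_{D\in\mathcal D}a_DD$, with $a_D\in\mathbb Q_{\ge0}$, such that each $D\in\mathcal D$ carries an $H'$-trivial ray.*

*(2) Suppose that every finite set of the $D_i$ is elliptic. Then $I$ is finite. If moreover no divisor has type $\mathfrak B_2$, then some effective combination $B$ of the $D_i$ is negative on all $r_i$.*

*Proof.* By (K1), the vectors $(a_D)\ge0$ for which $H'$ is nef form a rational polyhedron, defined by the rays carried by $\mathcal D$. It is bounded because $\mathcal D$ is elliptic. Take a vertex maximizing $\sum a_D$. If some $D$ carried no $H'$-trivial ray, we could increase $a_D$. This proves (1).

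In particular, the members of $\mathcal D$ are $f_{H'}$-exceptional, so there are fewer than $\rho$ of them. This gives the finiteness in (2). To obtain $B$, apply (1) to all the $D_i$ with $H$ ample, and put $B=H'-H$. ∎

## 2. Divisors contracted to points

In this section we assume two further properties. They are proved for $\rho\ge6$ in Sect. 3.

**(P1)** $NEF(X)=\{x: xr_i\ge0\text{ for all }i\in I\}$.

**(P2)** For every $H$ and every non-zero $\gamma\in\sum_{D\in Z(H)}N(D)$, there is $j\in I$ with $\gamma D_j>0$.

### 2.1. Neighbours

Fix $H$. We call $j\in I$ a *neighbour* of $D\in Z(H)$ if $D_j$ meets $D$ and $D_j\not\subset\operatorname{Exc}(H)$. We then put $c_j=DD_j$.

**Lemma 2.1.1.** *Let $j$ be a neighbour of $D\in Z(H)$.*

*(1) We have $c_jD<0$ and $r_jD>0$. The cone $N(D_j)\cap\overline{NE}(X)$ is two-dimensional, with edges $r_j$ and $c_j$. The divisor $D_j$ carries only $r_j$.*

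*(2) $D_j$ meets no other member of $Z(H)$.*

*(3) Let $k\neq j$ be a neighbour of $D$ with $DD_jD_k>0$. Then $c_j$ and $c_k$ are not proportional, and*
$$D_jD_k=\alpha r_j+\beta c_j=\alpha'r_k+\beta'c_k,\qquad \alpha,\alpha'>0,\quad\beta,\beta'\ge0.$$

*Proof.* (1) Since $H^2D_j>0$, $HDD_j=0$ and $c_j\ne0$, (K2) gives $c_jD<0$. We have $Hc_j=0$, while $H$ is positive on every ray carried by $D_j$. The rest follows from Lemma 1.2.1.

(2) Suppose $D_j$ also meets $D'\in Z(H)$. Then $D'D_j$ is $H$-trivial, hence a positive multiple of $c_j$. So $DD'D_j<0$. But $DD'$ is a non-negative combination of $H$-trivial rays, and $D_j$ is non-negative on these.

(3) By (1), $D_j\ne D_k$. So $D_jD_k$ is an effective cycle on both divisors, and it has the two expressions with non-negative coefficients. Intersecting with $D$ gives $\alpha,\alpha'>0$. If $c_j$ and $c_k$ were proportional, then $N(D_j)=N(D_k)$, and (1) would give $j=k$. ∎

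**Lemma 2.1.2.** *Let $E$ have type $\mathfrak B_2$, and take its neighbours with respect to $H_E$.*

*(1) One three-dimensional space $M\supset N(E)$ contains $N(D_j)$ for all neighbours $j$.*

*(2) For no neighbour $j$ is the set $\{E,D_j\}$ elliptic.*

*(3) Some non-zero effective nef $\mathbb Q$-divisor, supported on $E$ and its neighbours, vanishes on $N(E)$.*

*Proof.* Put $s_j=(eD_j)/(e'D_j)\in[0,\infty]$. By (P2) for $\pm(e-e')$, both values $>1$ and values $<1$ occur.

Let $s_j>s_k$. By (1-2), $ED_jD_k>0$ and $c_j=\mu\big((e'D_j)e+(eD_j)e'\big)$. Lemma 2.1.1(3) gives

$$\alpha r_j+ue'=\alpha'r_k+u'e,\tag{2-1}$$

where $u=\mu(\beta\, eD_j-\beta' eD_k)$ and $u'=\mu(\beta' e'D_k-\beta\, e'D_j)$. Since $r_j$ and $r_k$ span different extremal rays, $uu'>0$. Also
$$u\,(e'D_k)+u'(eD_k)=\mu\beta\big((eD_j)(e'D_k)-(e'D_j)(eD_k)\big)\ge0 .$$
Hence $u,u'>0$.

By (2-1), $N(E)+\mathbb Rr_j=N(E)+\mathbb Rr_k$ whenever $s_j\ne s_k$. As at least two values occur, (1) follows.

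For (2), we may assume $s_j\ge1$ by symmetry. Choose $k$ with $s_k<1$. If $\{E,D_j\}$ were elliptic, Lemma 1.2.3 would give a nef class $H'=H_E+aE+bD_j$ vanishing on $r_j$ and on one of $e,e'$. Since $H'e\ge H'e'$, it vanishes on $e'$. Then (2-1) gives $H'r_k=0$, whereas $H'r_k\ge H_Er_k>0$.

For (3), take $s_j>1>s_k$. By (2), there are effective nef divisors $aE+D_j$ and $a'E+D_k$. Some positive combination $P$ of them has $Pe=Pe'$. Then $P+\frac12(Pe)E$ is as required. ∎

### 2.2. Connected components

A *chain of length $n\geq1$* is a sequence of rays $r_0,\dots,r_n$ with different divisors $D_0,\dots,D_n$ such that:

- $r_0$ has type (I), and the other rays have type (II);
- $r_iD_j>0$ if $|i-j|=1$;
- $D_i\cap D_j=\emptyset$ if $|i-j|>1$.

**Proposition 2.2.1.** *Let $\mathcal E$ be a connected component of $\operatorname{Exc}(H)$ containing a member of $Z=Z(H)$. Then one of the following holds.*

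*(A) There is a chain $r_0,\dots,r_n$ with $\mathcal E=D_0\cup\dots\cup D_{n-1}$. These $n$ divisors lie in $Z$, and $r_n$ is their only neighbour.*

*(B) $\mathcal E$ is a single divisor of type $\mathfrak B_2$.*

*(C) $\mathcal E=Q\cup T$, where $Q\in Z$ carries one ray $q$ and $T\notin Z$ carries one ray $t$. Moreover $N(Q)=\langle q,t\rangle$, and some neighbour $j$ of $Q$ has $tD_j>0$.*

*Proof.* If $\mathcal E$ contains a divisor of type $\mathfrak B_2$, Lemma 2.1.2(2) gives (B). So assume that each divisor of $\mathcal E$ carries one ray.

*Case 1: some divisor of $\mathcal E$ is not in $Z$.* All $H$-trivial curves on such a divisor lie in the ray it carries. Choose such a divisor $T$, with ray $t$, meeting some $Q\in Z$, with ray $q$.

Any member of $Z$ meeting $T$ meets it in curves of $t$. So it is orthogonal to $t$, by Lemma 1.2.1(2). The same lemma gives $qT>0$. The cone $N(Q)\cap\overline{NE}(X)$ has edges $q,t$ and contains no third extremal ray. Hence $T$ is the only exceptional divisor outside $Z$ which meets $Q$.

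A prime divisor positive on $t$ meets both $Q$ and $T$. By what we have just seen, it is not exceptional. By (P2), there is such a divisor $D_j$. Every member of $Z$ meeting $T$ then meets $D_j$, so it equals $Q$ by Lemma 2.1.1(2). An exceptional divisor $T'\ne T$ outside $Z$ which met $T$ would have $tT'=0$. It would then contain a curve of $t$, which is impossible.

Finally, suppose that $D\in Z\setminus\{Q\}$ meets $Q$. Then $D$ misses $D_j$ and $T$. Write $QD=\alpha q+\beta t$ with $\alpha,\beta\ge0$. Intersecting with $D_j$ gives $\beta=0$, and then intersecting with $T$ gives $\alpha=0$. This contradiction proves (C).

*Case 2: all divisors of $\mathcal E$ are in $Z$.* The class $-B_{\mathcal E}$ is not nef. By (P1), $B_{\mathcal E}r_j>0$ for some $j$, so a neighbour exists.

We show, by induction on the number of divisors of $\mathcal E$, that any neighbour $j$ completes $\mathcal E$ to a chain. By Lemma 2.1.1(2), $D_j$ meets exactly one divisor $D$ of $\mathcal E$. Let $r$ be its ray. The divisor $D_j$ vanishes on the other rays of $\mathcal E$ but not on $N(D)$. So $rD_j>0$, by Lemma 1.2.2.

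If $\mathcal E=D$, then $N(D)=\mathbb Rr$, and $r$ has type (I). Otherwise consider the big and nef class $H'=H+\varepsilon D_j$ for a small rational $\varepsilon>0$. We have $\operatorname{Exc}(H')\subset\operatorname{Exc}(H)$. The divisor $D$ is not exceptional for $H'$, and the other divisors of $\mathcal E$ lie in $Z(H')$. By Lemma 2.1.1(2), exactly one of them meets $D$. So they form a connected component of $\operatorname{Exc}(H')$ with neighbour $r$, and the induction applies.

It remains to prove uniqueness. Suppose that $k\ne j$ is another neighbour. Both chains start at the unique ray of type (I) in $\mathcal E$, so both $D_j$ and $D_k$ meet $D=D_{n-1}$. The classes $c_j,c_k\in N(D)$ are proportional: either $n=1$, or both lie in the line $N(D)\cap D_{n-2}^\perp$. Since $c_jD<0$, the ray $r$ occurs in the expression of $c_j$ given by Lemma 1.2.2. Hence $DD_jD_k=c_jD_k>0$, contrary to Lemma 2.1.1(3). ∎

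### 2.3. Basic Theorem

**Basic Theorem 2.3.1.** *Assume (P1), (P2) and $\rho\ge4$. Suppose that $Z(H)\neq\emptyset$ for some $H$. Then $I$ is a disjoint union of chains $r_{a,0},\dots,r_{a,n_a}$, $1\le a\le k$, with the following properties.*

*(1) $\rho=1+n_1+\dots+n_k$.*

*(2) Each chain supports an effective nef divisor $P_a$ which is positive on its last ray and vanishes on its other rays.*

*(3) For $a\ne b$ we have $r_{b,n_b}D_{a,n_a}>0$. Apart from the last divisors, divisors of different chains do not meet.*

*(4) $NEF(X)$ is a cone over $\Delta^{n_1}\times\dots\times\Delta^{n_k}$. The facets of the $a$-th simplex are given by the $a$-th chain.*

*Proof.* Choose $H$ with $Z=Z(H)$ as large as possible. Let $\mathcal E_1,\dots,\mathcal E_k$ be the components of $\operatorname{Exc}(H)$ containing members of $Z$, and let $Z_a$ be the set of members in $\mathcal E_a$. Put $W_a=\sum_{D\in Z_a}N(D)$. This is the span of the rays of $\mathcal E_a$.

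In case (A), $\dim W_a=\#Z_a$, because the matrix $(r_iD_{j+1})_{0\le i,j<n}$ is triangular and invertible. In cases (B) and (C), $\dim W_a=2$ and $\#Z_a=1$.

*Step 1. The sum of the $W_a$ is direct.* By Lemma 2.1.1(2), each $D_j$ is non-zero on at most one $W_a$. So if $\sum w_a=0$ with $w_a\in W_a$, then every $w_a$ is orthogonal to all $D_j$. By (P2), it is zero. Since $H$ vanishes on the $W_a$, we get $\sum\dim W_a\le\rho-1$.

*Step 2.* For each $a$ we construct a space $M_a\supset W_a$ of dimension $\dim W_a+1$, and a big and nef effective $\mathbb Q$-divisor $P_a$, such that:

- $P_a$ vanishes on $W_a$;
- $P_a$ is supported on $\mathcal E_a$ and its neighbours;
- $N(D)\subset M_a$ for each component $D$ of $P_a$.

In case (B), use Lemma 2.1.2. In cases (A) and (C), let $j$ be the neighbour given by Proposition 2.2.1, and put $M_a=W_a+\mathbb Rr_j$. This space contains $N(D_j)$. In case (C) it also contains $N(T)=\langle t,TD_j\rangle$.

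If $D_j$ and the divisors of $\mathcal E_a$ formed an elliptic set, Lemma 1.2.3 would give $H'$ vanishing on $M_a$ and on all $W_b$. Then $Z(H')\supset Z\cup\{D_j\}$, against the choice of $H$. So this set supports a big and nef divisor. Applying Lemma 1.2.3 to that divisor and to $\mathcal E_a$, we obtain $P_a$.

*Step 3.* The class $P_a$ vanishes on all $W_b$, so $Z(P_a)=Z$ by maximality. Let $z\in M_a^\perp$. Then $zP_a=0$. By (K3), $z=\sum z_b$ with $z_b$ in the span of $Z_b$. The class $z_a$ vanishes on $W_a$, so $z_a^2=0$. Also $z_aH=0$, and (K2) with $w=A$ gives $z_a=0$. Therefore
$$\rho-1-\dim W_a=\dim M_a^\perp\le\sum_{b\ne a}\#Z_b\le\sum_{b\ne a}\dim W_b\le\rho-1-\dim W_a .$$
So equality holds throughout, and $\rho=1+\sum\dim W_b$.

If $k\ge2$, we get $\#Z_b=\dim W_b$ for every $b$, so all components are of kind (A). If $k=1$, the same holds because $\rho\ge4$. We thus have $k$ chains satisfying (1). Each $P_a$ is a positive multiple of $H$, which gives (2).

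*Step 4.* If $j$ belonged to none of the chains, $D_j$ would miss all members of $Z$. It would then be a positive multiple of $H$, contradicting $r_jD_j<0$. So the chains exhaust $I$.

The disjointness in (3) follows from Lemma 2.1.1(2). The inequality in (3) then follows from $r_{b,n_b}P_a>0$.

Finally, $H^2$ is proportional to $HP_a\in M_a$. Hence $M_a=\mathbb RH^2\oplus W_a$ and $N_1(X)=\mathbb RH^2\oplus\bigoplus W_a$. By (P1), the compact section $\{xH^2=1\}$ of $NEF(X)$ is a product of $k$ polytopes. The $a$-th has dimension $n_a$ and is given by $n_a+1$ inequalities, so it is a simplex. ∎

## 3. The nef cone and the cubic hypersurface

In this section $\rho\ge6$. Put $F(x)=x^3$. By (K2), no derivative $\partial_zF$ with $z\ne0$ vanishes identically.

### 3.1. Property (P1)

**Lemma 3.1.1.** *There is no non-empty open subset $\Omega$ of $\partial NEF(X)$ on which $F=0$ and $c_2>0$.*

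*Proof.* Suppose that $\Omega$ exists. We may take it to be a cone. By (1-1), it has no rational points.

*Step 1. There is $h\in\Omega$ with $h\gamma\ne0$ and $h^2L\neq0$ for all non-zero rational $\gamma\in N_1(X)$ and $L\in N^1(X)$.*

By Baire's theorem, it suffices to show that none of these functions vanishes on an open subset $\Omega'\subset\Omega$. Such an $\Omega'$ is a topological manifold of dimension $\rho-1$. If it lay in a rational hyperplane, it would be open there and would contain rational points.

If $\partial_LF$ vanished on $\Omega'$, then $F$ and $\partial_LF$ would have a common factor. So $F=\ell q$ over $\mathbb Q$ with $\ell$ linear, and $q$ vanishes on an open part of $\Omega'$. Since no derivative of $F$ is zero, $q$ has rank at least $\rho-1\ge5$. Thus $\Omega'$ contains an open piece of the smooth locus of the real quadric $q=0$. By Meyer's theorem this locus has a rational point. Projection from that point shows that rational points are dense in it, a contradiction.

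*Step 2. All integral classes $L$ in some open cone $U\ni h$ satisfy*

$$c_2L\le10\,|L^3|+36.\tag{3-1}$$

Take $A$ very ample and $S\in|A|$ smooth. By Step 1, $h^2A>0$ and $h$ is positive on all curves. So $h|_S$ is ample, by the Nakai criterion for real classes.

The hypersurface $F=0$ is smooth at $h$. By invariance of domain, it coincides with $\Omega$ near $h$. We can therefore choose $U$ so that every $L\in U$ is ample on $S$ and has the form $h'+sA$, with $h'\in\Omega$ and $h'^2A>0$. For integral $L$ we have $s\ne0$. Recall that $12\chi(L)=2L^3+c_2L$.

If $s>0$, then $L$ is ample. By the non-negativity of the $\Delta$-genus [Fu], $\chi(L)=h^0(L)\le L^3+3$. This gives (3-1).

If $s<0$, then $h'^2L<0$, so $h^0(L)=0$. Kodaira vanishing gives $H^1(S,L+mA)=0$ for $m\ge1$. Hence $H^2(X,L)$ embeds in $H^2(X,L+mA)$ for all $m\geq 1$, so it vanishes. Thus $\chi(L)\le0$, which again gives (3-1).

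*Step 3. We find classes violating (3-1).* Choose a complement $V$ of $\mathbb Rh$ in $(h^2)^\perp$. Write $L=\xi h+v+\eta A$ with $v\in V$, and put
$$Q(L)=\xi\eta\,h^2A+hv^2 .$$
This indefinite form is preserved by the unimodular maps $g_T(\xi,v,\eta)=(\xi/T,v,T\eta)$. Fix $0<\varepsilon<c_2h/30$.

Every lattice in $N^1(X)$ has a non-zero vector with $|Q|<\varepsilon$. If $Q$ is degenerate, apply Minkowski's theorem to a thin cylinder around a line in its kernel. If $Q$ is non-degenerate and proportional to a rational form on the lattice, use Meyer's theorem. The remaining case is the Oppenheim conjecture, proved by Margulis [Ma].

Let $\Lambda$ be the lattice of integral classes. By Mahler's criterion, along some sequence $T_m\to\infty$ the lattices $g_{T_m}\Lambda$ either converge or contain non-zero vectors tending to $0$. In both cases we obtain non-zero $L_m\in\Lambda$ with $g_{T_m}L_m$ bounded and $|Q(L_m)|<\varepsilon$.

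So $v_m$ and $\xi_m\eta_m$ are bounded, and $\eta_m\to0$. By Step 1, $\eta_m\ne0$. Discreteness of $\Lambda$ then forces $|\xi_m|\to\infty$. After changing signs, $\xi_m\to+\infty$, and $L_m\in U$ for large $m$. Now
$$L_m^3=3\xi_mQ(L_m)+O(1),\qquad c_2L_m=\xi_m\,c_2h+O(1).$$
So (3-1) gives $c_2h\le30\varepsilon$, a contradiction. ∎

**Proposition 3.1.2.** *Big classes are dense in $\partial NEF(X)$, and (P1) holds.*

*Proof.* By Lemma 3.1.1 and (K1), the hyperplanes $r_i^\perp$ and $c_2^\perp$ cover a dense subset of $\partial NEF(X)$. Hence
$$NEF(X)=\{x:\ c_2x\ge0,\ xr_i\ge0\text{ for all }i\}.\tag{3-2}$$

Suppose that big classes are not dense. Then $F$ vanishes on an open piece of $c_2^\perp$, so $F(x)=(c_2x)q(x)$. Differentiating, we get
$$3x^2D_i=(c_2D_i)\,q(x)+(c_2x)\,\partial_{D_i}q(x).$$
The left side depends on at most two linear forms. If $c_2D_i\ne0$, then $F$ would depend on at most four linear forms, which is impossible. So all $D_i$ lie in $c_2^\perp$, where $F=0$.

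It follows that every finite set of the $D_i$ is elliptic. No $D_i$ has type $\mathfrak B_2$, since (1-2) gives $E^3>0$. For the divisor $B$ of Lemma 1.2.3(2), the class $-B$ is nef by (3-2). So $B=0$ and $I=\emptyset$. Then $NEF(X)$ is a half-space, which is absurd.

Thus the $r_i^\perp$ alone cover a dense subset of the boundary, and (P1) follows. ∎

### 3.2. Property (P2)

**Lemma 3.2.1.** *A nef class $y\neq0$ with $y^2=0$ spans a rational ray, and it vanishes on $N(D)$ for all $H$ and all $D\in Z(H)$.*

*Proof.* Suppose first that all finite sets of the $D_i$ are elliptic. Then $NEF(X)$ is rational polyhedral, by Lemma 1.2.3 and (P1). If $y=x+x'$ with $x,x'$ nef, then $Ax^2=Axy=0$. So $x$ is proportional to $y$, by the Hodge index theorem. Thus $y$ spans an edge of $NEF(X)$, and this edge is rational.

Otherwise, some rational combination $P$ of the $D_i$ is big and nef. Let $R$ be the smallest rational subspace containing $y$. The form $x^2D_i$ vanishes on $r_i^\perp$, so it is a product of two rational linear forms. One of them vanishes at $y$, hence on $R$. Thus $xx'D_i=0$ for all $x,x'\in R$ and all $i$.

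If $\dim R\ge2$, choose a rational $z\in R\setminus\{0\}$ with $zP^2=0$. Since $z^2P=0$, (K3) shows that $z$ is a combination of members of $Z(P)$. Hence $zP=0$ and $yz^2=0$. As $yP^2>0$, (K2) gives $yz=0$. The rational subspace $\{x:xz=0\}$ therefore contains $R$, so $z^2=0$. Now (K2) with $w=A$ gives $z=0$, a contradiction. So we may take $y$ rational.

Suppose that $y$ is non-zero on $N(D)$ for some $D\in Z(H)$. Then $yD\neq0$. Since $yH^2>0$ and $yHD=0$, (K2) gives $yD^2<0$. The class $yD\in\overline{NE}(X)$ is $H$-trivial, so it is a positive combination of some rays $r_i$. All of them are $y$-trivial, because $y^2=0$. One of them is carried by $D$, because $yD^2<0$.

This ray has type (II), and $y$ is the pull-back, under its contraction, of a nef class which is positive on the image of $D$. By (K5), $c_2y>0$. This contradicts (1-1). ∎

**Proposition 3.2.2.** *Property (P2) holds.*

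*Proof.* Let $\gamma$ be as in (P2), and suppose that $\gamma D_j\le0$ for all $j$. Put $\gamma_s=A^2-s\gamma$ for $s\ge0$, and fix a norm on $N^1(X)$. There is $c>0$ such that
$$\gamma_sD_j\ge A^2D_j\ge c\|D_j\|\quad\text{for all }j.$$
By Proposition 3.1.2, every $x\in\partial NEF(X)$ is a limit of classes $x_m$ with $x_m^2D_{j_m}=0$ for some $j_m$. Hence $\gamma_s$ is never the square of a boundary class.

The squares of ample classes form an open subset of $N_1(X)$, by (K2) and the inverse function theorem. Since $\gamma H=0$ and $\gamma\neq0$, the class $\gamma$ is positive on some big class. So $\gamma_s$ lies outside this open set for large $s$. Let $s_0>0$ be the first value for which it does.

For $s<s_0$, write $\gamma_s=x_s^2$ with $x_s$ ample. Since $\gamma_{s_0}$ is not the square of a nef class, $\|x_s\|\to\infty$ as $s\to s_0$. A limit point $y$ of $x_s/\|x_s\|$ is nef and has $y^2=0$.

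The Khovanskii–Teissier inequality $(x_s^3)^2A^3\le(x_s^2A)^3$ shows that $x_s^3$ is bounded. Hence $y\gamma_{s_0}=\lim x_s^3/\|x_s\|=0$. So $y\gamma=yA^2/s_0>0$, contrary to Lemma 3.2.1. ∎

## 4. Application to the Picard number

### 4.1. Proof of Theorem 0.1

Suppose that $\rho\ge6$ and that $X$ has no small extremal ray and no fibration. By Sect. 3, (P1) and (P2) hold.

Consider rays of type (II) with different divisors, such that $r_iD_j=0$ if and only if $r_jD_i=0$. Then $(-r_iD_j)$ is a generalized Cartan matrix. By [Kac, Theorem 4.3], the set of divisors is elliptic exactly when this matrix has finite type. If the matrix is indecomposable and not of finite type, then some positive combination $P$ of the divisors either vanishes on all these rays (affine type) or is positive on all of them.

*Case 1: $Z(H)=\emptyset$ for all $H$.* Then all rays have type (II), and no divisor has type $\mathfrak B_2$.

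Suppose that $r_iD_j=0<r_jD_i$. Then $N(D_j)=\langle r_i,r_j\rangle$. Adding a multiple of $D_j$ to a supporting class of $r_i$, we get $H$ with $D_j\in Z(H)$. This is excluded, so the remarks above apply to all finite sets of rays.

By Lemma 1.2.3(2) and (P1), there is a non-elliptic set. Let $L\subset I$ index a minimal one, and take $P$ as above. It is nef, hence big. The affine type is impossible, since it gives $P^3=0$ by Lemma 1.2.1(1). So the matrix of $L$ is strictly hyperbolic, that is, its diagram is a Lannér diagram. By their classification (see [N, Table 4.3]), either $\#L\le4$, or $L$ is a cycle of five vertices with four simple edges and one double edge.

Since $Z(P)=\emptyset$, (K3) gives $N_1(X)=\sum_{i\in L}N(D_i)$. Let $R$ be the span of the $r_i$, $i\in L$. If $j$ and $k$ are adjacent to $i$ in $L$, then Lemma 1.2.1(1) gives
$$\frac{D_iD_j}{r_iD_j}\equiv\frac{D_iD_k}{r_iD_k}\pmod R.\tag{4-1}$$
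So $N_1(X)/R$ is spanned by the class $D_iD_j$ of any one edge, and $\rho\le\#L+1$.

For the cycle of five vertices, applying (4-1) around the cycle gives $D_iD_j\equiv2^{\pm1}D_iD_j \pmod R$. Thus $N_1(X)=R$. In all cases $\rho\le5$, a contradiction.

*Case 2: some $Z(H)$ is non-empty.* We apply Basic Theorem 2.3.1. By its part (4), there is a nef class $x$ which vanishes on the $\rho-1$ rays of type (II) and is positive on those of type (I).

The divisors of type (II) form an elliptic set. Otherwise they would support a big divisor $P$, and $x^2P=0$. This forces $x^2D=0$ for every effective $D$, whereas $x$ is ample on $D_{1,0}$.

So these rays form a connected Dynkin diagram. It has no cycles, so part (3) gives $k\le2$, and the diagram is a path. As it has at least five vertices, it is of type $\mathbf A$, $\mathbf B$ or $\mathbf C$. Thus all its edges are simple, except possibly one double edge at an end.

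One of the chains, say $r_0,\dots,r_n$, has $n\ge3$. Put
$$\tau=\frac{(r_0D_1)(r_1D_0)}{-r_0D_0},\qquad m_i=(r_iD_{i+1})(r_{i+1}D_i)\quad(1\le i<n).$$
By Lemma 1.2.1(3), $\tau$ is a positive element of $\frac12\mathbb Z\cup\frac13\mathbb Z$.

Let $P=\sum u_iD_i$ be the divisor of part (2). Since $D_0,\dots,D_{n-1}$ form an elliptic set, $u_n>0$. The equations $Pr_i=0$ for $i<n$ then show that all $u_i$ are positive. Define
$$p_1=2-\tau,\qquad p_{i+1}=2-m_i/p_i .$$
Successive elimination gives $p_iu_i=(r_iD_{i+1})u_{i+1}$ for $1\le i<n$, and $Pr_n=-p_nu_n$. Hence $p_1,\dots,p_{n-1}>0>p_n$.

We now go backwards, using $p_i=m_i/(2-p_{i+1})$. There are three possibilities (compare [N, Table 4.5]).

- All $m_i=1$. Then $\frac{n-2}{n-1}<2-\tau<\frac{n-1}{n}$. For $n\ge3$ this interval misses $\frac12\mathbb Z\cup\frac13\mathbb Z$.
- $m_1=2$ and the other $m_i$ equal $1$. Then $n-1<2/\tau<n$. So $\tau<1$, that is, $\tau\in\{\frac13,\frac12,\frac23\}$. But then $2/\tau$ is an integer.
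- $m_{n-1}=2$ and the other $m_i$ equal $1$. This edge is at an end of the diagram only if $k=1$, so $n\ge5$. Then $\frac34\le\frac{n-2}{n-1}<2-\tau<1$, which is impossible.

This proves Theorem 0.1. ∎

### 4.2. Proof of Theorem 0.2

We use one of the well-known orbifolds of the quintic (compare [GP]). Let $C=\{g=0\}$ be a smooth plane quintic. Let $\mu_5$ act on
$$V=\{x_0^5+x_1^5=g(x_2,x_3,x_4)\}\subset\mathbb P^4$$
by $(x_0,x_1)\mapsto(\zeta x_0,\zeta^{-1}x_1)$. The action preserves the holomorphic 3-form and is free outside $C=V\cap\{x_0=x_1=0\}$. Along $C$, the quotient is locally the product of a disc and an $A_4$ singularity.

Blowing up the singular curve twice, we obtain a crepant resolution $X$ of $V/\mu_5$. It is a Calabi–Yau manifold. The exceptional divisors $D_1,\dots,D_4$ are $\mathbb P^1$-bundles over $C$. Since $V/\mu_5$ is $\mathbb Q$-factorial of Picard number $1$, we have $\rho(X)=5$.

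Let $D_0$ and $D_5$ be the strict transforms of the images of $\{x_0=0\}$ and $\{x_1=0\}$. Both are planes. The six divisors $D_0,\dots,D_5$ span $N^1(X)$. Consecutive ones meet transversally along a copy of $C$, and the others are disjoint. Let $r_0,r_5$ be lines in the two planes, and let $r_1,\dots,r_4$ be the fibres. Then
$$(r_iD_j)=\begin{pmatrix}-3&5&0&0&0&0\\1&-2&1&0&0&0\\0&1&-2&1&0&0\\0&0&1&-2&1&0\\0&0&0&1&-2&1\\0&0&0&0&5&-3\end{pmatrix}.$$
This matrix has rank $5$. So the $r_i$ span $N_1(X)$, and
$$5D_0+3D_1+D_2=D_3+3D_4+5D_5.\tag{4-2}$$

The section $D_0D_1=5r_0$ of $D_1$ has self-intersection $-15$. The disjoint section $D_1D_2$ therefore has class $5r_0+15r_1$. Its self-intersection on $D_2$ is $(5r_0+15r_1)D_1=-5$. The cone of curves of a ruled surface with a negative section is spanned by that section and a fibre. By symmetry, every curve on $D_0\cup\dots\cup D_5$ is thus a non-negative combination of the $r_i$.

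Now let $x\ne0$ satisfy $xr_i\ge0$ for all $i$. By (4-2), we can write $x=\sum u_iD_i$ with $u_2=u_3$. Then
$$x(r_0+3r_1+r_2)=x(r_3+3r_4+r_5)=2u_2,$$
so $u_2>0$. The inequalities $xr_2\ge0$ and $xr_1\ge0$ give $u_0\ge u_1\ge u_2$. Similarly $u_5\ge u_4\ge u_3$. All $u_i$ are positive, so $x$ is big. It is non-negative on the curves inside $\bigcup D_i$ and on all other curves, so it is nef.

Hence every non-zero nef class is big, and $\overline{NE}(X)$ is spanned by $r_0,\dots,r_5$. The curves of each $r_i$ sweep out a divisor, so no extremal ray is small. ∎

## 5. Concluding remarks

Theorem 0.1 answers Question 6.1 of [N], with the optimal constant, for manifolds without small extremal rays. It says nothing about fibrations when small rays are present. The proof uses only the classical cases (K4) of semiampleness, and not the general theorem announced in [OA].

Suppose that $\rho\ge2$, that there are no small rays, and that all non-zero nef classes are big. Then (P1) is immediate, and (P2) holds because the class $y$ in the proof of Proposition 3.2.2 cannot exist. So Sect. 2 also applies to such manifolds with $\rho=4$ or $5$. The example of Sect. 4.2 has two chains of length $2$, and its nef cone is a cone over a product of two triangles.
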